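\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\MST}{MST}

\title{An Approximation Scheme for Asymmetric TSP in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the asymmetric traveling salesman problem, the cost $c(u,v)$ of going from $u$ to $v$ may differ from the cost of coming back. We study instances whose cities are points of $\R^d$ and whose costs are within a factor $\beta$ of the Euclidean distances. For all fixed $d$, $\beta$ and $\eps>0$, we give a randomized polynomial-time algorithm that finds a tour of cost at most $1+\eps$ times the optimum. In particular, TSP has a polynomial-time approximation scheme under every asymmetric norm in every fixed dimension. To our knowledge, only constant-factor approximations were previously known in polynomial time.
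\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ cities, with nonnegative costs $c(u,v)$ that satisfy the triangle inequality $c(u,w)\le c(u,v)+c(v,w)$. The \emph{asymmetric traveling salesman problem} (ATSP) asks for a cheapest directed cycle through $P$. We write $\OPT$ for its cost. An instance is \emph{$\beta$-geometric} if $P\subset\R^d$ and
\[
|uv|\le c(u,v)\le\beta\,|uv|\qquad\text{for all }u,v\in P,
\]
where $|uv|$ is the Euclidean distance. No other relation between the costs and the coordinates is assumed. This covers travel times in a bounded wind or on hilly ground, and distances in a network of one-way streets with bounded detours.

\paragraph{Geometric TSP.}
For symmetric costs, low dimension leads to a polynomial-time approximation scheme (PTAS). Arora~\cite{Aro} and Mitchell~\cite{Mit} proved this for the Euclidean plane, and Arora's scheme works in every fixed dimension. Rao and Smith~\cite{RS} made it faster using light spanners. For doubling metrics, Talwar~\cite{Tal} gave a quasi-polynomial scheme and Bartal, Gottlieb and Krauthgamer~\cite{BGK} gave a PTAS. The last result covers all \emph{symmetric} $\beta$-geometric instances.

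\paragraph{Asymmetric TSP.}
Svensson, Tarnawski and V\'egh~\cite{STV} gave the first constant-factor approximation for ATSP. The ratio was improved by Traub and Vygen~\cite{TV} and by Vygen~\cite{Vyg}, and Hajiaghayi and Yun~\cite{HY} recently reached about $12.26$. A $\beta$-geometric instance can also be symmetrized. Running the scheme of~\cite{BGK} on $(c(u,v)+c(v,u))/2$ and taking the better orientation gives ratio $(1+\beta)/2+\eps$.

The symmetric schemes rely on \emph{patching}, which modifies a tour so that it crosses the boundary of each region only a few times. Patching reverses long pieces of the tour, and with asymmetric costs this can lose a constant factor. If the cities lie on many concentric circles in a vortex, a good tour follows all the circles in the same direction. It then has a large net flux through small regions, which a dynamic program must record. With Arora's polylogarithmic number of portals per region, there are quasi-polynomially many flux vectors.

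\begin{question}\label{q}
Does low dimension still lead to a PTAS when the costs are asymmetric?
\end{question}

\subsection{Our Contribution}

We answer Question~\ref{q} positively for geometric instances.

\begin{theorem}\label{thm:main}
For all fixed $d$, $\beta\ge1$ and $\eps>0$, there is a randomized polynomial-time algorithm that, given a $\beta$-geometric instance in $\R^d$, returns a tour of cost at most $(1+\eps)\OPT$ with probability at least $1/2$.
\end{theorem}

The costs are rational. Euclidean distances and uniform random reals are handled at unit cost, and are used only to make combinatorial choices. A bound on $\beta$ is necessary, since every instance with positive costs is $\beta$-geometric for some $\beta$, and ATSP is APX-hard~\cite{KLS}.

An \emph{asymmetric norm}, or convex distance function, has the form $\phi(z)=\max_{a\in A}\langle a,z\rangle$, where $A$ is a convex body with the origin in its interior. Here no bound on the asymmetry is needed.

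\begin{corollary}
For every fixed asymmetric norm $\phi$ on $\R^d$, TSP with costs $\phi(v-u)$ has a randomized PTAS.
\end{corollary}

\begin{proof}
By John's theorem, after a linear change of coordinates, $A$ lies between the balls of radii $1$ and $d$ around some point $a_0$. The costs $\phi(v-u)-\langle a_0,v-u\rangle$ are $d$-geometric, and the linear term vanishes on every tour.
\end{proof}

\paragraph{Techniques.}
We cut the instance into \emph{cells}, each attached by constantly many portals to a very short \emph{skeleton} (Section~\ref{sec:cells}). A cell can be solved by dynamic programming for any prescribed flux through its portals. A linear program chooses a distribution of solutions in each cell, and balances the flux only in expectation (Section~\ref{sec:alg}). Cells with little flux are rounded independently, and their errors mostly cancel along the skeleton.

The main step handles cells with large flux (Section~\ref{sec:mix}). We prove that the optimal cost of such a cell is almost a \emph{convex} function of the flux. Given two solutions, we refine the cell until their difference is locally a nearly parallel flow. We then split this flow lengthwise, using the first solution on one half and the second on the other.

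Several ingredients come from earlier work. Portals, light spanners and the isolation of sparse instances are from~\cite{Aro,RS,BGK}, and rounding inside the ellipsoid method is from~\cite{CFLP}. The skeleton is analyzed with the ball growth of Jerrard~\cite{Jer} and Sandier~\cite{San}. Lengthwise splitting is a discrete form of lamination in the calculus of variations~\cite{Dac}. Our version uses an energy-increment argument, Lipschitz truncation~\cite{AF} and Crofton's formula.

\subsection{Related Work}

\paragraph*{Restricted asymmetric instances.}
Constant-factor algorithms for digraphs of bounded genus~\cite{OS} and for nearly embeddable digraphs~\cite{MSS} preceded the general result. Behrendt et al.~\cite{BCF} study algorithms parameterized by the amount of asymmetry. These works do not give approximation schemes.

\paragraph*{Vehicle routing.}
Many paths also cross a single region in Euclidean capacitated vehicle routing. The recent schemes of Sitters~\cite{Sit} and Friggstad et al.~\cite{FGM} describe these paths using the cyclic order of the portals around a square. Our argument does not use planarity.

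\section{Covers, skeletons and cells}\label{sec:cells}

\paragraph{Preliminaries.}
We assume $d\ge3$, adding zero coordinates if necessary. Constants in $O(\cdot)$ depend only on $d$ and $\beta$, and the accuracy parameters $\delta$ and $\eta$ are sufficiently small. Balls $B(u,r)$ are closed. $\MST(S)$ is the Euclidean length of a minimum spanning tree of $S$. It is at most twice the length of any connected graph containing $S$.

A \emph{flow} $x$ assigns nonnegative weights to arcs $e=(u,v)$. We write $\len(x)=\sum_e x_e|e|$ and $c(x)=\sum_e x_ec(e)$. The \emph{boundary} $\partial x$ is inflow minus outflow. For a set $U$, $x[U]$ is the restriction to arcs inside $U$, and $\cut(U)$ is the weight of the arcs with exactly one end in $U$.

For a finitely supported $g$ with sum zero, the \emph{transport norm} $\|g\|$ is the least length of a flow with boundary $g$. The minimum is attained by a flow from the negative to the positive points of $g$, which can be chosen integral if $g$ is. By duality, $\|g\|=\max\langle f,g\rangle$ over $1$-Lipschitz functions $f$ on $\R^d$. Writing $|g|_1=\sum_u|g(u)|$, we have
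\begin{equation}\label{eq:sep}
|g|_1\le 2\|g\|/\sigma\qquad\text{if the support of $g$ is $\sigma$-separated.}
\end{equation}

A \emph{rooted set} is a pair $(V,R)$ with $\emptyset\ne R\subseteq V\subseteq P$. A \emph{cover} of $(V,R)$ is an integral flow on $V$ whose boundary is supported on $R$ and whose arcs, ignoring directions, connect every point of $V$ to $R$. By Euler's theorem, a cover is a sum of walks that start and end in $R$ and together visit $V\setminus R$. It can therefore be \emph{shortcut} to a cover of $(V',R)$ for any $R\subseteq V'\subseteq V$, with the same boundary and no larger cost. A cover of $(P,\{p\})$ can be shortcut to a tour.

\paragraph{Reroutings.}
\emph{Inserting} $p$ into an arc $(u,v)$ replaces it by $(u,p)$ and $(p,v)$, with loops deleted. The \emph{excess} of the insertion is $2\min(|up|,|vp|)$. A \emph{rerouting} turns every arc $e$ of the complete digraph into a walk by insertions, of total excess $\ex(e)$, and gives each arc of the walk to an \emph{owner}. For a flow $z$, let $z_a$ be the flow received by owner $a$, and let $\ex(z)=\sum_e z_e\ex(e)$. The map $z\mapsto z_a$ is linear, and
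\begin{equation}\label{eq:reroute}
\sum_a\partial z_a=\partial z,\qquad \sum_a\len(z_a)\le\len(z)+\ex(z),\qquad \sum_a c(z_a)\le c(z)+\beta\ex(z).
\end{equation}

\subsection{Light Spanners and Independent Errors}

The \emph{greedy $2$-spanner} of $S$ examines pairs by increasing distance, and adds $uv$ unless there is already a path of length at most $2|uv|$. Its edges have the leapfrog property, which passes to subsets. The leapfrog theorem gives the following.

\begin{lemma}[{\cite[Chapters 14 and 15]{NS}}]\label{lem:spanner}
Let $H$ be the greedy $2$-spanner of a finite set $S\subset\R^d$. For every $S'\subseteq S$, the edges of $H$ with both ends in $S'$ have total length $O(\MST(S'))$.
\end{lemma}

\begin{lemma}\label{lem:indep}
Let $g_a$ be independent random vectors with sum zero, supported on $T$, with $|g_a|_1\le F$ always. Then
\[
\E\Big\|\sum_a(g_a-\E g_a)\Big\|=O\Big(\sqrt{F\cdot\MST(T)\cdot\textstyle\sum_a\E\|g_a\|}\Big).
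\]
\end{lemma}

\begin{proof}
Route an optimal flow for $g_a$ along shortest paths of the greedy $2$-spanner of $T$. Let $f_a(e)$ be the signed flow on edge $e$. Then $|f_a(e)|\le F$ and $\sum_e|e||f_a(e)|\le2\|g_a\|$. The variance of $\sum_af_a(e)$ is at most $F\sum_a\E|f_a(e)|$. So the expectation is at most $\sum_e|e|\,(F\sum_a\E|f_a(e)|)^{1/2}$. Apply Cauchy--Schwarz and Lemma~\ref{lem:spanner}.
\end{proof}

\subsection{Expanding Flows Have Short Skeletons}

A flow $x$ is \emph{$\delta$-expanding} in $(V,R)$ if $\diam(U)\cut(U)\ge\delta\len(x[U])$ for all $U\subseteq V\setminus R$. We first reduce to this case.

\begin{lemma}\label{lem:split}
Given a flow $x$ on $(V,R)$, we can compute in polynomial time a rerouting with $\ex(x)\le5\delta\len(x)$ whose owners, called \emph{parts}, are rooted sets $(V_0,R),(V_1,\{p_1\}),(V_2,\{p_2\}),\dots$ such that:
\begin{itemize}
\item Each $x_i$ is $\delta$-expanding in part $i$, and each arc gives at most one arc to each part.
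\item If $\partial z$ is supported on $R$, then $\partial z_i=0$ for $i\ge1$. If $z$ is a cover, so is each $z_i$.
\item Any covers of the parts sum to a cover of $(V,R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rad(U)$ be the least radius of a ball that contains $U$ and is centered in $P$. Call $U\subseteq V\setminus R$ \emph{loose} if $\rad(U)\cut(U)<\delta\len(x[U])$. We can test whether a set contains a loose set by minimizing the submodular function $r\cut(U)-\delta\len(x[U])$ inside each of the $O(n^2)$ relevant balls $B(u,r)$. Hence we can find an inclusion-minimal loose set $U$.

Choose $p\in U$ and insert it into every arc with exactly one end in $U$. Give the arcs inside $U$ to a new part $(U,\{p\})$, delete $U\setminus\{p\}$ from $V$, and repeat. When no loose set remains, what is left is part $0$.

For subsets of $U\setminus\{p\}$, the insertions change neither the cut nor the inner flow. By minimality, the new part is expanding. Each visit of a walk to $U$ becomes a closed walk through $p$, and the boundary at points of $U\setminus\{p\}$ is unchanged. The statements on boundaries and covers follow by induction. Finally, let $s=\len(x[U])$ before the step. The step has excess at most $4\delta s$ and shortens the remaining flow by at least $(1-2\delta)s$. Summing gives the bound on $\ex(x)$.
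\end{proof}

The next lemma finds a short set $T$ away from which an expanding flow is sparse, up to a small exception. We write $J(U)=\sum_{u\in U}J(u)$.

\begin{lemma}\label{lem:skeleton}
For every $\delta$ and $D\ge1$ there is $\kappa$ with the following property. Let $x$ be $\delta$-expanding in $(V,R)$, let $\mu=\len(x)$, and suppose $x\ge y$ for some cover $y$. In polynomial time we can find sets $R\subseteq T\subseteq V$ and $Q\subseteq V$, and numbers $J(u)\ge0$ with $J(V)=O(\mu/D)$, such that:
\begin{enumerate}
\item[(S1)] $\MST(T)=O(\MST(R)+\mu/D)$.
\item[(S2)] If $\diam(U)\le r\le\dist(U,T)/10$, then $\sum_e x_e\min(|e|,r)\le2\kappa r+J(U)$, where the sum is over the arcs with an end in $U$.
\item[(S3)] A forest of length $O(\mu/D)$ connects every point of $V$ to $Q$. Every $S\subseteq Q$ with $\diam(S)\le\dist(S,T)/20$ has $\MST(S)=O(\kappa\diam(S))$.
\end{enumerate}
\end{lemma}

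\begin{proof}
Put $\lambda_0=4D/\delta$ and $\kappa=4D^2e^{\lambda_0}/\delta$. For $u\in V$ and $r$ a power of two, let $m(u,r)$ be the sum of $x_e\min(|e|,r)$ over the arcs with an end in $B(u,r)$. The ball is \emph{dense} if $m(u,r)\ge\kappa r$. Disjoint dense balls have total radius at most $2\mu/\kappa$. A dense ball $B$ is \emph{anchored} if $\cut(W)\ge D$ whenever $B\cap V\subseteq W\subseteq V\setminus R$. Otherwise it is \emph{stray}.

Fix a power of two $r_0$ just below a quarter of the smallest distance in $V$. The status of $B(u,r)$ is the same for all $r\le r_0$. The selections below use only radii $r\ge r_0$, so they involve polynomially many balls.

\medskip\noindent\textbf{Anchored balls.}
Scan the anchored balls by increasing radius, selecting one whenever its double is disjoint from the doubles of those already selected. Let $T$ consist of $R$ and the selected centers. Every anchored ball $B(u,r)$ then has $\dist(u,T)\le4r$. (For $r\le r_0$ we get $u\in T$.)

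For each selected $B(u,r)$, averaging gives $s\in[r,2r]$ with $r\cut(B(u,s))\le m(u,2r)$. These bounds sum to at most $2\mu$. Move all points of $B(u,s)$ to $u$. The resulting flow has length at most $5\mu$, and it has weight at least $D$ on every cut separating a selected center from the image of $R$. The cut relaxation of Steiner tree has integrality gap at most $2$~\cite{GW}. So a forest of length $10\mu/D$ connects the centers to the image of $R$. Joining that image to $R$ takes length at most $4\mu/\kappa$. This proves (S1).

\medskip\noindent\textbf{Stray balls.}
Let $\rho(u)$ be the largest radius of a stray ball centered at $u$, or $0$ if there is none. Thus
\begin{equation}\label{eq:notdense}
B(u,r)\text{ is not dense if }\rho(u)<r<\dist(u,T)/4.
\end{equation}
Scan the points with $\rho(u)>0$ by decreasing $\rho(u)$, selecting $B(u,\rho(u))$ whenever $u$ is not yet covered. Let $Z$ be the set of selected centers. Every scanned point $u$ lies in a selected ball of radius at least $\rho(u)$, and distinct $u,u'\in Z$ have $|uu'|>\max(\rho(u),\rho(u'))$. As in Besicovitch's covering theorem~\cite[Chapter 2]{Mat}, each selected ball meets $O(1)$ earlier ones, so these balls form $O(1)$ disjoint families. Define
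\[
Q=Z\cup\{u:\rho(u)=0\},\qquad J(u)=\sum_{e\ni u}x_e\min(|e|,\rho(u)).
\]

Fix one disjoint family. Contract each of its balls, contract $R$, and root a Gomory--Hu tree at $R$. Take the maximal subtrees that hang from edges of capacity less than $D$. They give disjoint sets $W_i\subseteq V\setminus R$ with $\cut(W_i)<D$, and the points of each ball lie in a single $W_i$.

For each $i$ separately, grow the balls of $W_i$ during the time interval $[0,\lambda_0]$. Each radius $r$ grows at rate $r$. Whenever two balls meet, replace them by the smallest ball containing both. The total radius increases by a factor of at most $e^{\lambda_0}$.

Consider an arc $e$ inside $W_i$ and one of its ends $u$. The distance from $u$ to the complement of its ball never decreases, and it grows at rate $r$. It is at most $|e|$ as long as the other end is outside that ball. Hence the time integral of $\sum_B r_B\cdot(\text{weight of the arcs inside $W_i$ cut by }B)$ is at most $2\len(x[W_i])$. Stop at a time when this sum is at most its average. Call the sets $C=W_i\cap B$ \emph{clusters}, and let $r_C=r_B$. Summing over all $i$, and then using expansion,
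\[
\sum_Cr_C\cut(C)\le\frac{2\mu}{\lambda_0}+De^{\lambda_0}\frac{2\mu}{\kappa}=\frac{\delta\mu}{D},
\qquad\sum_C\len(x[C])\le\frac{2\mu}{D}.
\]

Take the clusters of all $O(1)$ families. Each $u$ with $\rho(u)>0$ can be assigned to a cluster $C\ni u$ that meets $Z$ and has $r_C\ge\rho(u)$. The points assigned to $C$ contribute at most $2\len(x[C])+r_C\cut(C)$ to $J(V)$, so $J(V)=O(\mu/D)$. Every component of $y[C]$ has an arc of $y$ to or from the outside of $C$. Therefore $\MST(C)\le\len(x[C])+2r_C\cut(C)$, which gives the forest in (S3).

\medskip\noindent\textbf{Sparsity.}
In (S2), if $\rho\ge r$ on all of $U$, the sum is at most $J(U)$. Otherwise apply \eqref{eq:notdense} to a point $u\in U$ with $\rho(u)<r$ and the power of two in $[r,2r)$.

In (S3), let $s=\diam(S)>0$. By the separation of $Z$, some $u\in S$ has $\rho(u)<s$. Let $r$ be the power of two in $[2s,4s)$. Then $B(u,r)$ misses $R$, and $m(u,r)<\kappa r$ by \eqref{eq:notdense}. Consider the components of $y[B(u,r)]$ that meet $S$. Each of them, together with an arc to or from the outside, contributes at least $r/2$ to $m(u,r)$. So there are at most $2\kappa$ of them, and their total length is at most $2\kappa r$. Joining each to $u$ gives $\MST(S)=O(\kappa s)$.
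\end{proof}

\subsection{Cells}

Following~\cite{BGK}, call a set \emph{$K$-sparse} if each of its subsets $S$ has $\MST(S)\le K\diam(S)$.

\begin{lemma}\label{lem:cells}
There are constants $N=N(\delta)$ and $K=K(\delta,D)$ with the following property. For $x$ as in Lemma~\ref{lem:skeleton}, we can compute in expected polynomial time a \emph{skeleton} $T\supseteq R$, a family of \emph{cells}, and a rerouting with $\ex(x)=O(\delta\mu)$. A cell $a$ has an interior $V_a$, portals $\Pi_a\subseteq T$ and a radius $r_a$. The interiors partition $V\setminus T$. Every rerouted arc is either \emph{free}, with both ends in $T$, or is owned by a cell $a$ and lies in $V_a\cup\Pi_a$. Moreover:
\begin{enumerate}
\item[(C1)] $\MST(T)=O(\MST(R)+\mu/D)$.
\item[(C2)] Each arc gives at most one arc to each cell. If $\partial z$ is supported on $R$, then $\partial z_a$ is supported on $\Pi_a$. If $z$ is a cover, then $z_a$ is a cover of $(V_a\cup\Pi_a,\Pi_a)$.
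\item[(C3)] Points of $V_a$ have distance between $r_a$ and $Nr_a$ from $T$, and $\diam(V_a\cup\Pi_a)\le Nr_a$. The portals are $(r_a/N)$-separated, and $|\Pi_a|\le N$.
\item[(C4)] A ball of radius $r'$ meets the interiors of $O((r'/r)^d)$ cells with $r\le r_a\le r'$.
\item[(C5)] The cells with $\len(x_a)>Kr_a$ have $\sum_a\len(x_a)=O(\delta\mu)$.
\item[(C6)] For the set $Q$ of Lemma~\ref{lem:skeleton}, each set $S_a=(Q\cap V_a)\cup\Pi_a$ is $K$-sparse.
\end{enumerate}
\end{lemma}

It will be important that $N$ does not depend on $D$.

\begin{proof}
Take $T$, $Q$ and $J$ from Lemma~\ref{lem:skeleton}. Call $h(u)=\dist(u,T)$ the \emph{height} of $u$. Put $L=\lceil1/\delta\rceil$ and $W=2^L/\delta$. Partition $V\setminus T$ into bands by cutting the values $\log_2h(u)$ into randomly shifted intervals of length $L$. Partition the band with heights in $[r,2^Lr)$ by a randomly shifted grid of side $Wr$. Each nonempty class is an interior $V_a$, with $r_a=r$. Let $\Pi_a$ be a maximal $\delta r$-separated subset of the points of $T$ within distance $Wr$ of $V_a$. This gives (C1), (C3) and (C4).

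An arc inside one interior goes to that cell, and an arc inside $T$ is free. Into every other arc, insert the point of $T$ nearest to its lower end. Two points with $0<h(v)\le h(u)$ are separated with probability $O(\delta|uv|/h(v))$, and the insertion has excess at most $2h(v)$. So the expected excess is $O(\delta|uv|)$.

It remains to treat an arc, in either direction, between $u\in V_a$ and $t\in T$. If $|ut|\le Wr_a$, there is a portal within $\delta r_a\le\delta|ut|$ of $t$. Otherwise there is a portal within $2\cdot2^Lr_a\le2\delta|ut|$ of $u$. Insert this portal, give the arc at $u$ to $a$, and make the other arc free. Now (C2) holds, and $\E\ex(x)=O(\delta\mu)$. We resample until $\ex(x)$ is at most twice this bound.

The arc that $e$ gives to $a$ has length at most $\min(|e|,Nr_a)+\ex(e)$. Split $V_a$ into $O(N^d)$ sets of diameter at most $r_a/20$, and apply (S2) to each. This gives
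\[
\len(x_a)\le N'(\kappa r_a+J(V_a))+\ex_a,\qquad N'=O(N^{d+1}),\qquad\sum_a\ex_a\le2\ex(x).
\]
We may increase $D$ at the outset so that $D\ge N'/\delta$. Then (C5) holds for $K\ge2N'\kappa$. For (C6), intersect a subset of $S_a$ with the same $O(N^d)$ sets, apply (S3) to each piece, and join the pieces and the portals.
\end{proof}

\section{The Approximation Scheme}\label{sec:alg}

The algorithm needs two more lemmas. The first solves a single cell and is proved in Appendix~\ref{sec:dp}. The second is the convexity statement and is proved in Section~\ref{sec:mix}. It only asserts existence.

\begin{lemma}\label{lem:dp}
Fix $\delta$ and $K$. Let $(S,\Pi)$ be a rooted set with $S$ being $K$-sparse, and let $g$ be an integral vector on $\Pi$ with sum zero. In time polynomial in the input size and $|g|_1$, we can find a cover with boundary $g$ that, with probability at least $1/2$, costs at most $1+\delta$ times the cheapest such cover.
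\end{lemma}

\begin{lemma}\label{lem:mix}
For every $\delta$ and every power of two $q$ there is $\Lambda$ such that, for any covers $X_1,\dots,X_q$ of $(V,R)$, some cover $Z$ satisfies
\[
\Big\|\partial Z-\frac1q\sum_i\partial X_i\Big\|\le\Lambda\MST(R),\qquad c(Z)\le\frac{1+\delta}{q}\sum_ic(X_i)+\Lambda\MST(R).
\]
\end{lemma}

We repeat every call to Lemma~\ref{lem:dp} often enough that, with probability $0.99$, all calls in the algorithm succeed. We assume below that they do. Let $y$ be a tour of length at most $2\MST(P)\le2\OPT$.

\begin{lemma}\label{lem:round}
Let $x$ be a flow on $P$ with $\partial x=0$, and let $\mu=\len(x+y)$. In expected polynomial time we can find either a linear inequality that holds for all tours and fails for $x$, or a random tour of expected cost at most $c(x)+O(\delta\mu)$. The bit length of the inequality is polynomial in the size of the instance.
\end{lemma}

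\begin{proof}
Let $N=N(\delta)$, let $q\ge(N+2)/\delta^2$ be a power of two, and take $\Lambda$ from Lemma~\ref{lem:mix}. Put $F=2\Lambda N^3/\delta^2$ and $D=F/\delta^2$. Apply Lemma~\ref{lem:split} to $x+y$ with a single root. Then apply Lemma~\ref{lem:cells} to every part. Together these give one rerouting with $\ex(x+y)=O(\delta\mu)$. Let $\mu_i=\len(x_i+y_i)$ for a part $i$ and $\mu_a=\len(x_a+y_a)$ for a cell $a$.

For each cell and each integral $g$ on $\Pi_a$ with sum zero and $|g|_1\le2n+2\Lambda N^3$, compute a cover $X_a(g)$ of $(S_a,\Pi_a)$ by Lemma~\ref{lem:dp}. Since $|\Pi_a|\le N$, this table has polynomial size.

\medskip\noindent\textbf{The test.}
If $z$ is a tour, then $z_a$ is a cover with at most $n$ arcs, and it can be shortcut to $S_a$. Hence
\begin{equation}\label{eq:test}
\big(\partial z_a,\,(1+\delta)c(z_a)\big)\in\operatorname{conv}\big\{(g,t):\ g\text{ integral},\ |g|_1\le2n,\ t\ge c(X_a(g))\big\}.
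\end{equation}
The left side is linear in $z$, and the right side is an explicit polyhedron of fixed dimension. If \eqref{eq:test} fails for $z=x$ in some cell, we return a violated inequality.

Otherwise, by Carath\'eodory's theorem, each cell has a random table entry $X_a$ with at most $N+2$ outcomes such that $|\partial X_a|_1\le 2n$, $\E\,\partial X_a=\partial x_a$ and $\E\,c(X_a)\le(1+\delta)c(x_a)$.

\medskip\noindent\textbf{Expensive outcomes.}
Let $\varphi$ be the flow formed by the free arcs of $x$. If an outcome of $X_a$ costs more than $\mu_a/\delta$, add it to $\varphi$, weighted by its probability. Replace that outcome by the sum of $y_a$ and its reversal, shortcut to $S_a$. The replacement has boundary zero and costs at most $2\beta\mu_a$. By Markov's inequality it is used with probability $O(\delta)$. Now every outcome costs at most $\mu_a/\delta$. With $\bar g_a=\E\,\partial X_a$, \eqref{eq:reroute} gives
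\begin{equation}\label{eq:budget}
\partial\varphi+\sum_a\bar g_a=0,\qquad c(\varphi)+\sum_a\E\,c(X_a)\le c(x)+O(\delta\mu).
\end{equation}

\noindent\textbf{Heavy cells.}
A cell is \emph{heavy} if $\mu_a\ge\Lambda N^2r_a/\delta$. Then $\Lambda\MST(\Pi_a)\le\delta\mu_a$ by (C3). Round the probabilities of the outcomes to multiples of $1/q$ that still sum to one. This changes the mean cost, and the mean boundary in transport norm, by at most $\delta\mu_a$. Apply Lemma~\ref{lem:mix} to the resulting $q$ covers. By \eqref{eq:sep}, the cover it gives has a boundary within the range of the table. So the table entry $Z_a$ that minimizes the left side below satisfies
\begin{equation}\label{eq:heavy}
c(Z_a)+\beta\|\partial Z_a-\bar g_a\|\le\E\,c(X_a)+O(\delta\mu_a).
\end{equation}

\noindent\textbf{Light cells.}
In every other cell, let $Z_a$ be an independent sample of $X_a$. By \eqref{eq:sep}, $|\partial Z_a|_1\le2N\mu_a/(\delta r_a)\le F$. Part $i$ has a single root, so its skeleton $T_i$ has $\MST(T_i)=O(\mu_i/D)$. Applying Lemma~\ref{lem:indep} to each part gives
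\begin{equation}\label{eq:light}
\E\Big\|\sum_{a\text{ light}}(\partial Z_a-\bar g_a)\Big\|=\sum_iO\big(\mu_i\sqrt{F/D}\big)=O(\delta\mu).
\end{equation}

\noindent\textbf{The tour.}
Compute a cheapest integral flow $Z'$ with boundary $-\sum_a\partial Z_a$. By integrality of minimum-cost flow and \eqref{eq:budget},
\[
c(Z')\le c(\varphi)+\beta\Big\|\sum_a(\partial Z_a-\bar g_a)\Big\|.
\]
To $Z'+\sum_aZ_a$ add, in both directions, a minimum spanning tree of each skeleton and a shortest forest as in (S3) for each part. This adds cost $O(\mu/D)$. The result is integral, has boundary zero, and connects all points of every part to its root. So it can be shortcut to a tour. By \eqref{eq:budget}, \eqref{eq:heavy} and \eqref{eq:light}, the expected cost is at most $c(x)+O(\delta\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $c(y)/(2\beta)\le\OPT\le c(y)$, one of constantly many guesses $B$ lies in $[\OPT,(1+\delta)\OPT]$. For each guess, run the ellipsoid method on the convex hull of the tours of cost at most $B$. Given a query $x$, first check that $0\le x\le1$, $\partial x=0$ and $c(x)\le B$. Then call Lemma~\ref{lem:round}, and stop if it returns a tour.

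After polynomially many violated inequalities, the ellipsoid method certifies that this $0/1$ polytope is empty~\cite[Chapter 6]{GLS}. For the correct guess it is not empty, so we obtain a tour of expected cost $(1+O(\delta))\OPT$. Return the best tour found. For $\delta$ a small multiple of $\eps$, the theorem follows from Markov's inequality applied to the cost minus $\OPT$.
\end{proof}

\section{Mixing Covers}\label{sec:mix}

The main case of Lemma~\ref{lem:mix} is that of two covers that are much longer than a tree on the roots.

\begin{lemma}\label{lem:half}
For every $\eta$ there is $\Lambda_0\ge1$ with the following property. Let $X,Y$ be covers of $(V,R)$ with $\mu=\len(X+Y)\ge\Lambda_0\MST(R)$. Then some integral flow $Z$ on $V$ connects every point to $R$ and satisfies
\[
c(Z)\le\tfrac12(c(X)+c(Y))+O(\eta\mu),\qquad\|\partial Z-\tfrac12(\partial X+\partial Y)\|=O(\eta\mu).
\]
\end{lemma}

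\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Consider two covers $X,Y$. Take $Z$ from Lemma~\ref{lem:half} if it applies. Otherwise let $Z$ be the cheaper cover, whose boundary error is at most $\Lambda_0\MST(R)$. Route $\frac12(\partial X+\partial Y)$ on a minimum spanning tree of $R$, and round the flow on each edge. This gives an integral vector $g$ on $R$ within transport distance $\MST(R)$ of it. Add to $Z$ an optimal integral flow for $g-\partial Z$. We obtain a cover with boundary $g$ and cost at most
\[
(1+O(\eta))\tfrac12(c(X)+c(Y))+O(\Lambda_0)\MST(R).
\]
Combine $X_1,\dots,X_q$ in pairs over $\log_2q$ rounds, with $\eta$ small in terms of $\delta$ and $q$.
\end{proof}

The \emph{moment} of a vector $g$ with sum zero is $M(g)=\sum_ug(u)\,u\in\R^d$. We have $M(\partial x)=\sum x_{uv}(v-u)$, so $|M(g)|\le\|g\|$. If $\len(x)$ is close to $|M(\partial x)|$, most of $x$ is nearly parallel. The next lemma splits such a flow into two balanced halves without breaking prescribed small pieces. We prove it in Section~\ref{sec:parallel}. Flows are drawn with straight segments.

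\begin{lemma}\label{lem:parallel}
Let $\Psi=\Psi_0+\sum_{e\in\mathcal E}\Psi_e$ be a sum of integral flows drawn in a set of diameter at most $\Delta$. Put
\[
m=\len(\Psi),\qquad\xi=m-|M(\partial\Psi)|+\len(\Psi_0).
\]
Let $K\ge1$, and let $0<\ell\le\Delta$ satisfy $\ell\,|\partial\Psi|_1\le\eta m$. Suppose that each $e\in\mathcal E$ has a number $0<h_e\le\ell$ such that:
\begin{enumerate}
\item[(i)] $\Psi_e$ has diameter at most $\eta^2h_e$;
\item[(ii)] every ball of radius $h_e$ centered on $\Psi_e$ contains length at most $Kh_e$ of $\sum_{e'\in\mathcal E}\Psi_{e'}$.
\end{enumerate}
Then there are signs $s_e=\pm1$ with
\[
\Big\|\sum_{e\in\mathcal E}s_e\,\partial\Psi_e\Big\|=O\Big(\eta m+\eta^{-2}\sqrt{m\xi}+K\ell\,\big(\Delta/(\eta\ell)\big)^d\Big).
\]
\end{lemma}

\subsection{The Refinement Tree}

We now prove Lemma~\ref{lem:half}. Put $k=\lceil\eta^{-6}\rceil$, $\delta=\eta/k$, $N=N(\delta)$ and $\gamma=\delta^2/N^2$. Start with $F_k=2$. For $j=k,\dots,1$, put $D_j=F_j/\delta^2$ and $K_j=K(\delta,D_j)$, and choose $F_{j-1}\ge2$ sufficiently large in terms of $\eta$, $N$, $D_j$ and $K_j$. Finally let $\Lambda_0=D_1$.

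We build a tree with levels $0,\dots,k$. Each node $a$ carries two flows $X_a,Y_a$, and we write $\mu_a=\len(X_a+Y_a)$ and $g_a=\partial X_a-\partial Y_a$. We call $\mu_a$ the length of the node. The top node is $(V,R)$ with the flows $X,Y$, and it is \emph{active}.

To refine an active node $b$ at level $j-1<k$, apply Lemma~\ref{lem:split} to $X_b+Y_b$. Then apply Lemma~\ref{lem:cells} with $D_j$ to part $0$, and call its skeleton $T_b$. The children of $b$ are the other parts, the cells, and the unit copies of free arcs. A copy that comes from $X_b$ has $Y_a=0$, and vice versa. Thus $g_b=\sum_ag_a$, and each $g_a$ is supported on $T_b$. We classify the children as follows.
\begin{itemize}
\item A child is \emph{small} if $|g_a|_1\le F_j$. This includes all parts and free arcs.
\item Any other child is \emph{discarded} if $\mu_a>K_jr_a$, or if $j\ge2$ and $r_a>\gamma r_b$.
\item The remaining children are active. They are cells, viewed as rooted sets $(V_a\cup\Pi_a,\Pi_a)$.
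\end{itemize}
A refinement increases total length by a factor of at most $1+O(\delta)$. Since $k\delta=\eta$, the leaves of the tree truncated at any level have total length at most $2\mu$. The same holds for the subtree of any node $b$, with $\mu_b$ in place of $\mu$. By \eqref{eq:sep}, an active node $b$ at level $j\ge1$ satisfies
\begin{equation}\label{eq:active}
\mu_b\ge\|g_b\|\ge F_jr_b/(2N).
\end{equation}

\begin{claim}\label{clm:inactive}
Let $b$ be active at level $j-1<k$. Then $\MST(T_b)=O(\mu_b/D_j)$, and the inactive children of $b$ have signs with $\|\sum_as_ag_a\|=O(\delta\mu_b)$.
\end{claim}

\begin{proof}
The roots of $b$ have a spanning tree of length at most $\mu_b/D_j$. For the top node this is the hypothesis. For the others it follows from $\MST(\Pi_b)\le N^2r_b$, \eqref{eq:active} and the choice of $F_{j-1}$. Now (C1) gives the first statement. By Lemma~\ref{lem:indep}, random signs on the small children give expected norm $O(\mu_b\sqrt{F_j/D_j})=O(\delta\mu_b)$.

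The cells with $\mu_a>K_jr_a$ have total length $O(\delta\mu_b)$ by (C5). The other discarded cells have $\gamma r_b<r_a\le Nr_b$. By (C4) there are $O((N/\gamma)^d)$ of them, each of length at most $K_jNr_b$. By \eqref{eq:active} and the choice of $F_{j-1}$, their total length is at most $\delta\mu_b$. So the discarded children may take any signs.
\end{proof}

Let $E_j$ be the total length of the inactive nodes at level $j$. Let $A_j=\sum_b|M(g_b)|$ over the active nodes at level $j$. We look for a level where the flow is nearly parallel.

\begin{claim}\label{clm:level}
There is $1\le j\le k-3$ such that $E_{j+1}+E_{j+2}=O(\mu/k)$ and $\sum_e\|g_e\|\le A_j+O(\mu/k)$, where $e$ ranges over the active nodes at level $j+2$.
\end{claim}

\begin{proof}
The triangle inequality gives $A_i\le A_{i+1}+E_{i+1}$. Hence $A_i+2(E_1+\dots+E_i)$ increases by at least $E_{i+1}$ from level $i$ to level $i+1$. It lies in $[0,4\mu]$, so for some $j$ it increases by $O(\mu/k)$ between levels $j$ and $j+3$. For this $j$,
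\[
E_{j+1}+E_{j+2}+E_{j+3}=O(\mu/k),\qquad A_{j+3}\le A_j+O(\mu/k).
\]

Let $e$ be active at level $j+2$, and let $f$ be $1$-Lipschitz with $\langle f,g_e\rangle=\|g_e\|$. Convolve $f$ with a smooth probability kernel of radius $s=\delta r_e/N$. The result $\tilde f$ is $1$-Lipschitz, is within $s$ of $f$, and has an $O(1/s)$-Lipschitz gradient. By \eqref{eq:sep}, $\langle\tilde f,g_e\rangle\ge(1-2\delta)\|g_e\|$.

The portals of an active child $a$ of $e$ have diameter at most $N\gamma r_e=\delta s$. On their convex hull, $\tilde f$ is a linear function of slope at most one plus an $O(\delta)$-Lipschitz function. So $\langle\tilde f,g_a\rangle\le|M(g_a)|+O(\delta\mu_a)$. An inactive child has $\langle\tilde f,g_a\rangle\le\mu_a$. Summing gives $\sum_e\|g_e\|\le A_{j+3}+E_{j+3}+O(\delta\mu)$, and $\delta\le1/k$.
\end{proof}

\begin{claim}\label{clm:active}
For this $j$, the active nodes at level $j+2$ have signs with $\|\sum_es_eg_e\|=O(\eta\mu)$.
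\end{claim}

\begin{proof}
Fix an active node $b$ at level $j$, and let $\mathcal E$ be the set of its active grandchildren. Let $\Psi_e$ be an optimal integral flow for $g_e$, and let $\Psi_0$ be one for $g_b-\sum_eg_e$. Then $\partial\Psi=g_b$ and $m\le2\mu_b$. We apply Lemma~\ref{lem:parallel} with
\[
\Delta=Nr_b,\qquad\ell=\eta r_b/(2N),\qquad h_e=r_a/4\quad\text{where $a$ is the parent of $e$}.
\]
The condition on $\ell$ follows from \eqref{eq:sep}. Also $h_e\le\gamma r_b\le\ell$. The flow $\Psi_e$ lies in the convex hull of $V_e\cup\Pi_e$, whose diameter is at most $N\gamma r_a\le\eta^2h_e$. This gives (i).

Since $V_e\subseteq V_a$, every point of $\Psi_e$ is within $r_a/4$ of $V_a$. Its distance from $T_b$ is therefore in $[3r_a/4,2Nr_a]$. Suppose that $\Psi_{e'}$, with parent $a'$, meets a ball as in (ii). Comparing distances from $T_b$ gives $r_a/(4N)\le r_{a'}\le4Nr_a$, and $V_{a'}$ comes within $2Nr_a$ of the center. By (C4) there are $O(N^{2d})$ such nodes $a'$. The flows below each of them have total length at most $2\mu_{a'}\le2K_{j+1}r_{a'}$. So (ii) holds with $K=O(N^{2d+1}K_{j+1})$.

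The last term in Lemma~\ref{lem:parallel} is $r_b$ times a function of $\eta$, $N$ and $K_{j+1}$. It is at most $\eta\mu_b$ by \eqref{eq:active} and the choice of $F_j$. The flows $\Psi_0$ of all nodes $b$ have total length at most $E_{j+1}+E_{j+2}$. So Claim~\ref{clm:level} gives $\sum_b\xi_b=O(\mu/k)=O(\eta^6\mu)$. By Cauchy--Schwarz, the middle terms sum to $O(\eta\mu)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:half}]
Truncate the tree at level $j+2$. By Claims~\ref{clm:inactive} and~\ref{clm:active}, its leaves have signs with $\|\sum_as_ag_a\|=O(k\delta\mu+\eta\mu)=O(\eta\mu)$. Let $Z^+$ use $X_a$ at the leaves with sign $+1$ and $Y_a$ at the others. Let $Z^-$ make the opposite choices. Add to both a closed tour of $T_b$ for every internal node $b$. By Claim~\ref{clm:inactive}, these tours cost $O(\eta\mu)$ in total.

Both flows connect every point to $R$, by induction up the tree. Indeed, at an internal node $b$, each cell is connected to its portals, the tour of $T_b$ connects the portals to the roots of $b$, and Lemma~\ref{lem:split} attaches the other parts. By \eqref{eq:reroute},
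\[
\partial Z^\pm=\tfrac12(\partial X+\partial Y)\pm\tfrac12\sum_as_ag_a,\qquad c(Z^+)+c(Z^-)\le c(X)+c(Y)+O(\eta\mu).
\]
Take the cheaper of $Z^+$ and $Z^-$.
\end{proof}

\subsection{Splitting a Nearly Parallel Flow}\label{sec:parallel}

It remains to prove Lemma~\ref{lem:parallel}. We cut space into narrow columns and replace the flow in each column by graphs of functions. We give opposite signs to the lower and upper halves of these graphs, as seen in a random direction. We then show that most pieces $\Psi_e$ receive only one sign.

\begin{proof}[Proof of Lemma~\ref{lem:parallel}]
Use orthonormal coordinates $(t,y)\in\R\times\R^{d-1}$, with the $t$-axis in the direction of $M(\partial\Psi)$. Consider a unit copy of an arc, with length $l$ and displacement $(\tau,\upsilon)$. Spread mass $|\upsilon|+|\tau|-\tau$ uniformly along it, and an additional mass $l$ if it belongs to $\Psi_0$. Call the resulting measure $\nu$, and let $\bar\nu$ be its total mass. Since $|\upsilon|^2\le2l(l-\tau)$, $\sum(l-\tau)\le\xi$ and $\xi\le2m$, we have
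\[
\bar\nu=O(\sqrt{m\xi}).
\]
The $\nu$-mass of a subwalk bounds three quantities: its variation in $y$, its length in $\Psi_0$, and the amount by which its length exceeds its advance in $t$.

\medskip\noindent\textbf{Columns.}
Decompose $\Psi$ into $|\partial\Psi|_1/2$ open walks and some closed walks. Cut the $t$-axis into randomly shifted intervals of length $\ell$. Suppose an open walk starts at or before such an interval $[t_0,t_0+\ell]$ and ends at or after it. The subwalk from its first arrival at $t_0$ to its first arrival at $t_0+\ell$ is a \emph{strand}. There are at most $m/\ell$ strands. The rest of $\Psi$ has length at most $\ell|\partial\Psi|_1+\bar\nu\le\eta m+\bar\nu$.

Cut $\R^{d-1}$ by a randomly shifted grid of side $\eta\ell$. A \emph{column} is the product of an interval and a grid cube. Keep a strand $p$ if $\nu(p)\le\eta^2\ell$ and the ball of radius $2\eta^2\ell$ around its initial $y$-value lies in one cube. It then belongs to the corresponding column. The strands that are not kept have expected total length $O(\eta m+\bar\nu/\eta^2)$.

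Call $e$ \emph{lost} if the $t$-range of $\Psi_e$ contains an endpoint of an interval. By (i), this has probability at most $\eta^2$. If $e$ is not lost, then (i) also shows that all kept strands meeting $\Psi_e$ belong to the same column.

\medskip\noindent\textbf{Graphs.}
For a kept strand $p$, let $(t,y_p(t))$ be its first point with coordinate $t$. Let $\nu_p$ be the image of $\nu$, restricted to $p$, under the running maximum of the $t$-coordinate. The subwalk between the first arrivals at $t$ and $t'$ has $\nu$-mass at most $\nu_p([t,t'])$.

Call $t$ \emph{regular} for $p$ if $\nu_p(I)\le|I|/2$ for every closed interval $I\ni t$. By the one-dimensional maximal inequality, the irregular times have measure at most $4\nu(p)$. The regular times form a finite union of closed intervals, because $\nu_p$ has finitely many atoms and otherwise a piecewise constant density. On this set, $y_p$ is $\frac12$-Lipschitz. Extend it linearly across the gaps, and by constants at the two ends. This gives a piecewise linear $\frac12$-Lipschitz function $\tilde y_p$. Its variation is at most $\nu(p)$, and its graph stays in the column.

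The \emph{core} consists of the points $(t,y_p(t))$ with $p$ kept and $t$ regular, counted separately for each strand. It is a common part of $\Psi$ and of the graphs, oriented by increasing $t$. A kept strand and its graph each have length $O(\nu(p))$ outside the core.

\medskip\noindent\textbf{Signs on the graphs.}
Fix a column with $\Phi\ge1$ graphs. Choose a uniform unit vector $w\in\R^{d-1}$, and choose $\theta$ uniformly in $[(1-\eta)\Phi/2,(1+\eta)\Phi/2]$. At time $t$, rank the graphs by $\langle w,\tilde y_p(t)\rangle$, breaking ties in a fixed order. Give sign $+1$ to the ranks at most $\theta$, and $-1$ to the others. We bound the boundary of the resulting signed flow.

At each end of the column, all but $\eta\Phi+2$ graphs can be paired with a graph of the opposite sign, at distance $O(\eta\ell)$. The imbalance is the same at both ends and can be carried along the column. So the ends contribute $O(\eta\Phi\ell+\ell)$ to the transport norm.

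Write each change of the ranking as a sequence of adjacent transpositions, using each pair at most once. A transposition of $p$ and $q$ at time $t$ changes signs with probability at most $1/(\eta\Phi)$ over $\theta$. It then contributes $2|\zeta(t)|$, where $\zeta=\tilde y_p-\tilde y_q$. If $\zeta(t)\ne0$, then almost surely the transposition occurs only when $\langle w,\zeta\rangle$ changes sign. A random hyperplane through the origin separates two vectors at angle $\alpha$ with probability $\alpha/\pi$. So the expected sum of $|\zeta(t)|$ over these sign changes is
\[
\frac1\pi\int|\zeta|\,\Big|\frac{d}{dt}\frac{\zeta}{|\zeta|}\Big|\,dt\le\int|\zeta'|\,dt\le\nu(p)+\nu(q),
\]
where we integrate over the times with $\zeta\ne0$. Summing over pairs, the changes of ranking contribute $O(\sum_p\nu(p)/\eta)$ in expectation.

\medskip\noindent\textbf{Signs on the pieces.}
Call $e$ \emph{split} if it is not lost and two core points of $\Psi_e$ have different signs. Fix a core point $(t,y_p(t))$ on a piece $\Psi_e$ that is not lost. Let $G$ be the number of graphs $q$ in its column with
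\[
|\langle w,\tilde y_q(t)-y_p(t)\rangle|\le2\eta^2h_e.
\]
By (i) and the Lipschitz bound, every other graph ranks below all core points of $\Psi_e$ or above all of them. So the ranks of these core points lie among $G$ consecutive values. Given $w$, the piece is split with probability at most $G/(\eta\Phi)$.

To bound $\E G$, let $n(t)$ be the number of strands in the column for which $t$ is irregular. A graph with $|\tilde y_q(t)-y_p(t)|>h_e/4$ is counted with probability $O(\eta^2)$, since $d-1\ge2$. Now consider a closer graph $q$ for which $t$ is regular. Take a time interval of length $h_e/4$ inside the column, with $t$ as an endpoint. By regularity, the corresponding subwalk of $q$ has length at most $3h_e/8$, of which at least $h_e/8$ is outside $\Psi_0$. It lies within distance $h_e$ of our core point. By (ii), there are at most $8K$ such graphs. Hence
\[
\E G\le n(t)+8K+O(\eta^2\Phi).
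\]
Integrate over $t$ and sum over $p$. The core of split pieces in this column has expected length $O(\sum_p\nu(p)/\eta+K\ell/\eta+\eta\Phi\ell)$.

If $e$ is neither lost nor split and has a core point, let $s_e$ be the sign of its core. Otherwise let $s_e=1$. The signed flow $\sum_es_e\Psi_e$ differs from the signed graphs only outside the core, on $\Psi_0$, and on lost or split pieces. The boundary of a signed flow has transport norm at most its length, so we may add up the bounds above. We have $\sum\Phi\ell\le m$ over all columns, and there are $O(\eta(\Delta/(\eta\ell))^d)$ nonempty columns. Therefore
\[
\E\Big\|\sum_es_e\,\partial\Psi_e\Big\|=O\big(\eta m+\bar\nu/\eta^2+K\ell(\Delta/(\eta\ell))^d\big).\qedhere
\]
\end{proof}

\section{Conclusion and Open Questions}

We have shown that ATSP has a randomized PTAS whenever its costs are within a constant factor of Euclidean distances in fixed dimension. Two questions remain. First, does the same hold for costs within a constant factor of a doubling metric? Our proof of convexity uses moments and random projections, which need the linear structure of $\R^d$. Second, can the running time be reduced to $f(\eps)\,n^{O(1)}$? Our exponent depends on $\eps$, and the recursion in Section~\ref{sec:mix} makes it tower-like in $1/\eps$.

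\appendix

\section{Covering a Sparse Set}\label{sec:dp}

We prove Lemma~\ref{lem:dp}. Let $H$ be the greedy $2$-spanner of $S$. We add arcs to $H$ so that it contains a nearly optimal cover and still has constant-size separators.

\begin{claim}\label{clm:box}
Let $A$ be an axis-parallel box with longest side $s$. The edges of $H$ with an end in $A$, drawn as segments, have total length $O(Ks)$ inside $A$.
\end{claim}

\begin{proof}
Edges of length at most $100\diam(A)$ contribute $O(Ks)$, by Lemma~\ref{lem:spanner} and sparsity. Suppose two longer edges $uv$ and $u'v'$, with $u,u'\in A$, have directions at angle at most $1/10$. Say $u'v'$ is examined later. Then $|vv'|\le|u'v'|-0.89|uv|$. At that moment $H$ already has a path from $u'$ to $v'$ of length at most $2|u'u|+|uv|+2|vv'|<2|u'v'|$, a contradiction. So there are only $O(1)$ longer edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
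Start with a cube containing $S$. Split every box $A$ that contains two or more points by a hyperplane through the middle third of its longest side, whose length we denote by $s(A)$. By Claim~\ref{clm:box}, at least half of the positions meet, inside $A$, only $O(K)$ of the edges with an end in $A$. Choose uniformly among these positions. The longest side shrinks by a factor of at least $3/2$ every $d$ splits, so the depth is polynomial. An edge leaving a box passes through one of its $2d$ facets. Hence $O(K)$ edges of $H$ leave each box.

For each box $A$, let $\mathcal N_A$ be a maximal $\delta^2s(A)$-separated subset of $S\cap A$ that contains all net points of the parent box lying in $A$. Let $\Gamma$ consist of the edges of $H$ in both directions, together with all arcs inside each $\mathcal N_A$. A point of $A$ with a $\Gamma$-neighbor outside $A$ is either in $\mathcal N_A$ or an end of an edge of $H$ leaving $A$. So each box has $O(K+\delta^{-2d})$ such \emph{border} points.

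Take a cheapest cover with boundary $g$. We may assume that it visits each point outside $\Pi$ once and has no cycle of arcs inside $\Pi$. Its number of arcs is then polynomial in $|S|$ and $|g|_1$. Let $(u,v)$ be one of them, and let $A$ be the box whose split separates $u$ from $v$. There are two cases.
\begin{itemize}
\item If $|uv|>\delta s(A)$, let $u',v'\in\mathcal N_A$ be nearest to $u,v$. Go from $u$ to $u'$ in $H$, take the arc $(u',v')$, and go from $v'$ to $v$ in $H$. The cost increases by $O(\delta|uv|)$.
\item Otherwise go from $u$ to $v$ in $H$, at cost at most $2\beta|uv|$. A box $A'$ containing both points separates them with probability at most $6|uv|/s(A')$. Summing over the nested boxes with $s(A')\ge|uv|/\delta$ shows that this case has probability $O(\delta)$.
\end{itemize}
Thus $\Gamma$ contains a cover with boundary $g$, polynomially many arcs, and expected cost at most $1+O(\delta)$ times the optimum.

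We find the cheapest cover in $\Gamma$ with polynomially bounded multiplicities by dynamic programming over the boxes. A partial solution for $A$ is an integral flow on the arcs of $\Gamma$ inside $A$. Every non-border point must already have its prescribed boundary value, and must be connected to $\Pi$ or to a border point. The state records the boundary values at the border points, their partition into components, and which components meet $\Pi$. There are polynomially many states. To combine two children, we enumerate the multiplicities of the constantly many arcs between their border points. Rescaling $\delta$ and applying Markov's inequality completes the proof.
\end{proof}

\end{document}
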